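\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\cS{\mathcal{S}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cG{\mathcal{G}}
\def\fB{\mathfrak{B}}
\def\fV{\mathfrak{V}}
\def\fF{\mathfrak{F}}
\def\bB{\mathbf{B}}
\def\bV{\mathbf{V}}
\def\eps{\varepsilon}
\def\Xe{\Xi_{\mathrm{exc}}}
\def\Xt{\Xi_{\mathrm{tot}}}

\title[Complete expansions for walks in a cone]{On the complete singular expansion of generating functions\\ counting walks in a cone, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

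\begin{document}
\maketitle

\begin{abstract}
Walks that take their steps in a finite set and stay in an orthant are counted by series which can be computed only in exceptional cases. The expansion of such a series at its dominant singularity governs the growth of its coefficients, and it carries obstructions to $D$-finiteness.

For excursions, Denisov and Wachtel obtained the first term of the asymptotics. Further terms have been reached through exact solutions, which are available on the line, for some planar models, and when a reflection principle applies.

We prove that a complete expansion in powers of $n$ and $\log n$ always exists. This holds in every dimension, for every non-singular weighted step set and every pointed rational polyhedral cone, both for excursions and for walks with a free endpoint. The exponents are generated by the Dirichlet eigenvalues of the cone and of the cones formed by subsets of its walls. Every eigenvalue of the cone, and not only the first one, yields an obstruction to $D$-finiteness. The proof replaces the kernel method by a functional equation which relates the walk at two different scales.
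\end{abstract}

\section{Introduction}

A \emph{model} in dimension $d$ is a finite set of steps $\cS\subset\Z^d$ together with positive weights $(\omega_s)_{s\in\cS}$. The weight of a walk is the product of the weights of its steps. We assume throughout that the model is \emph{non-singular}, which means that $\cS$ lies in no closed linear half-space. For $a,b\in\N^d$, let $e_n(a,b)$ be the total weight of the walks of length $n$ from $a$ to $b$ that stay in $\N^d$, and let $q_n(a)=\sum_b e_n(a,b)$.

Two questions are asked about the series $\sum_n e_n(a,b)t^n$ and $\sum_n q_n(a)t^n$: how their coefficients grow, and which equations they satisfy. Both lead to the behaviour of the series at a dominant singularity. For algebraic weights, there are three possibilities:
\begin{itemize}
\item \emph{the series is algebraic,} and it has a Puiseux expansion;
\item \emph{the series is transcendental and $D$-finite,} and it has an expansion with rational exponents and bounded powers of the logarithm (see \cite[Theorem 3]{BRS});
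\item \emph{the series is not $D$-finite,} and no general theory provides an expansion.
\end{itemize}

For small steps in the quadrant, the classification begun by Bousquet-M\'elou and Mishna \cite{BMM} rests on the kernel curve and on the group of the walk (see also \cite{DHRS}). Dreyfus, Elvey Price and Raschel \cite{DEPR} proved that the series in three variables is $D$-finite exactly when the group is finite. Hardouin \cite{Har} gave an algebraic proof of non-$D$-finiteness for infinite groups. These arguments use an elliptic curve, which is no longer available for large steps or for $d\geq3$.

In those cases, the main tool is the theorem of Denisov and Wachtel \cite{DW}. Up to periodicity, and for $a,b$ far from the walls, it gives
\[ e_n(a,b)\sim \kappa\,\mu^n n^{-\alpha_1-d/2}, \]
where $\alpha_1$ is determined by the first Dirichlet eigenvalue of a spherical simplex. The irrationality of $\alpha_1$ has been used to prove non-$D$-finiteness in \cite{BRS,BBMM,BPRT}. The growth rate of $q_n(a)$ was found by Garbit and Raschel \cite{GR}.

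Beyond the first term, complete expansions are known on the line \cite{BF}, for models with enough symmetries \cite{MW}, and for orbit-summable quadrant models \cite{Nes}. Chapon, Fusy and Raschel \cite{CFR} related the coefficients of such expansions to discrete polyharmonic functions. Elvey Price, Nessmann and Raschel \cite{EPNR} showed that logarithms appear in the quadrant. All these works start from an exact expression of the series. To our knowledge, no general existence theorem was available.

In this paper, we prove that for every model and every real $R$,
\begin{equation}\label{eq:intro}
e_n(a,b)=\mu^n\sum_{\zeta^p=1}\zeta^n\sum_{\gamma\in\Xi,\ \gamma\leq R} n^{-\gamma}P_{\zeta,\gamma}(\log n)+O(\mu^nn^{-R}),
\end{equation}
and that $q_n(a)$ has an expansion of the same form, whatever the drift (Theorem~\ref{thm:main}). Here $p$ is a positive integer, the $P_{\zeta,\gamma}$ are polynomials, and $\Xi$ is an explicit discrete set of real numbers. The orthant may be replaced by any pointed rational polyhedral cone.

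For instance, an octant model defines a spherical triangle with angles $\theta_1,\theta_2,\theta_3$ and Dirichlet eigenvalues $\alpha_j(\alpha_j+1)$. Each number $2\gamma$ in \eqref{eq:intro} is then of the form $\alpha_j+\alpha_{j'}+3$, plus a sum of terms $1$, $\alpha_l+\alpha_{l'}+1$ and $m\pi/\theta_i$ with $m\geq2$.

The coefficients in \eqref{eq:intro} are polyharmonic in $a$ and $b$ (Corollary~\ref{cor:poly}). For algebraic weights, if \emph{any} of the exponents $\alpha_j$ is irrational, then some excursion series is not $D$-finite (Theorem~\ref{thm:visible}). We do not decide which coefficients vanish for given $a$ and $b$, and we do not claim that the expansions converge.

The proof compares the walk, seen at scale $L$, with Brownian motion. The discrepancy is recorded along all intersections of walls at once, as a point $Y_L$ of a Banach algebra. It satisfies an exact equation $Y_{2L}=\mathcal R(Y_L)$, where $\mathcal R$ is analytic and has a \emph{compact} differential at $0$. The expansion then follows from the spectrum of this differential.

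The idea of reading corrections to scaling from a linearized renormalization map is due to Wegner \cite{Weg}. Rigorous maps of a similar kind were used by Gaw\c edzki and Kupiainen \cite{GK} and by Bach, Fr\"ohlich and Sigal \cite{BFS}. The role of the cones attached to the faces is familiar from elliptic problems in polyhedra \cite{Dau}. Our locality estimates use the methods of \cite{CT,CGT}.

Section~\ref{sec:prelim} defines the exponents, reduces the problem to centered models and establishes the functional equation. Section~\ref{sec:main} proves the theorems. The estimates on lattice resolvents are collected in Appendix~\ref{app}.

\section{Preliminaries on walks in cones}\label{sec:prelim}

\subsection{The exponents of a model}\label{subsec:exp}

Fix non-zero linear forms $\ell_1,\dots,\ell_N$ on $\R^d$ with rational kernels, and real numbers $r_1,\dots,r_N$. For $I\subset[N]=\{1,\dots,N\}$, put
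\[ D_I=\{n\in\Z^d : \ell_i(n)\geq r_i \text{ for } i\in I\},\qquad C_I=\{x\in\R^d:\ell_i(x)>0\text{ for }i\in I\}, \]
\[ V_I=\bigcap_{i\in I}\ker\ell_i,\qquad c_I=d-\dim V_I. \]
The index is dropped when $I=[N]$. We assume that $C\neq\emptyset$ and $V=0$. From now on, $e_n(a,b)$ and $q_n(a)$ count walks that stay in $D$.

We also assume that $\cS$ generates the group $\Z^d$. This is no restriction, since a walk stays in one coset of the lattice generated by $\cS$.

A model is \emph{centered} if its weights, then written $p_s$, satisfy $\sum p_s=1$ and $\sum p_ss=0$. For such a model, we give $\R^d$ the Euclidean structure whose positive Laplacian is
\[ \Delta=-\tfrac12\sum_s p_s(s\cdot\nabla)^2 . \]
We scale each $\ell_i$ to have norm $1$, and we normalize Lebesgue measure so that $\Z^d$ has covolume $1$. We write $\Delta_I$ for the Dirichlet Laplacian of $C_I$.

\begin{defn}
If $c_I\geq2$, let $\cA_I$ be the set of $\alpha>0$ such that $\alpha(\alpha+c_I-2)$ is a Dirichlet eigenvalue of the intersection of $C_I$ with the unit sphere of $V_I^\perp$. Put $\cA_I=\{1\}$ if $c_I=1$, and $\cA_\emptyset=\{0\}$. Let $\cM$ be the additive monoid generated by $1$ and by the numbers
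\[ \alpha+\alpha'+c_I-2\qquad (I\neq\emptyset,\ \alpha,\alpha'\in\cA_I). \]
Finally, put
\[ \Xe=\tfrac12(\cA+\cA+d+\cM),\qquad \Xt=\bigcup_{I\subset[N]}\tfrac12(\cA+\cA_I+c_I+\cM). \]
\end{defn}

For $I\neq\emptyset$, the cone $C_I$ lies in a half-space, so that $\cA_I\subset[1,\infty)$. Hence the non-zero elements of $\cM$ are at least $1$, and all the sets above are locally finite.

\subsection{Reduction to centered models}

For a centered model, let $P$ be the operator on $\ell^2(D)$ given by $(Pf)(n)=\sum_sp_sf(n-s)$, where $f$ is extended by zero. Brackets $\langle\cdot,\cdot\rangle$ denote bilinear pairings. We call a pair $(v,w)$ \emph{admissible} if:
\begin{itemize}
\item for some $\eta>0$, the map $t\mapsto e^{\eta|n|}v(t)$ is holomorphic from $\{|t|<1+\eta\}$ to $\ell^2(D)$;
\item the function $w$ on $D$ either has finite support, or is a bounded function of the form $n\mapsto x_1^{n_1}\cdots x_d^{n_d}$ with non-zero complex $x_j$.
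\end{itemize}
To such a pair we attach the series
\begin{equation}\label{eq:cG}
\cG(t)=\langle w,(1-tP)^{-1}v(t)\rangle .
\end{equation}

For a general model and a linear form $\xi$, put $S(\xi)=\sum_s\omega_se^{\xi(s)}$. This function is convex and tends to infinity with $\xi$. Let $\xi_0$ be its minimum point and let $\mu=S(\xi_0)$. The weights $p_s=\omega_se^{\xi_0(s)}/\mu$ define the \emph{centered model} attached to $(\cS,\omega)$, and
\begin{equation}\label{eq:tilt}
e_n(a,b)=\mu^ne^{\xi_0(a-b)}\langle\delta_b,P^n\delta_a\rangle .
\end{equation}

For walks with a free endpoint, let $\xi_1$ minimize $S$ on the cone $\sum_i\R_{\geq0}\ell_i$, and let $\mu_1=S(\xi_1)$. Consider the probability weights $\omega_se^{\xi_1(s)}/\mu_1$. Let $\mathfrak m$ be their mean, and put $I_1=\{i:\ell_i(\mathfrak m)=0\}$. Their image in $\Z^d/(\Z^d\cap V_{I_1})$, with the walls indexed by $I_1$, is a centered model. We call it the \emph{quotient model}.

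\begin{lemma}\label{lem:total}
The series $\sum_nq_n(a)(t/\mu_1)^n$ is of the form \eqref{eq:cG} for the quotient model and an admissible pair.
\end{lemma}

\begin{proof}
Minimality gives $\ell_i(\mathfrak m)\geq0$ for all $i$, and $\xi_1(\mathfrak m)=0$. So $\xi_1$ is a non-negative combination of the $\ell_i$ with $i\in I_1$. Let $P_D$ and $P_1$ be the transition operators of the new weights on $D$ and on $D_{I_1}$. Then
\[ q_n(a)=\mu_1^n\langle w,P_D^n\delta_a\rangle,\qquad w(b)=e^{\xi_1(a-b)}. \]

Let $\kappa_k(b)$ be the probability that the walk started at $a$ first leaves $D$ at time $k$, and does so at the point $b\in D_{I_1}$. Cutting a walk at this time gives
\[ (1-tP_D)^{-1}\delta_a=(1-tP_1)^{-1}v(t),\qquad v(t)=\delta_a-\sum_k\kappa_kt^k . \]
Since $\ell_i(\mathfrak m)>0$ for $i\notin I_1$, Chernoff's bound shows that the mass of $\kappa_k$ decays exponentially in $k$. Its support has diameter $O(k)$. Hence $v$ has the required holomorphy and decay. Finally, $w$ and $P_1$ are invariant under $\Z^d\cap V_{I_1}$, so we may sum over the cosets of this lattice.
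\end{proof}

From here until Theorem~\ref{thm:main}, the model is centered and $(v,w)$ is admissible. We put $t=1/(1+\eps)$ and regard $v$ as a function of $\eps$. Then $\cG(t)=(1+\eps)G(\eps)$, with
\[ G(\eps)=\langle w,(1-P+\eps)^{-1}v\rangle . \]

\subsection{Local families of operators}

All the objects below are families indexed by the subsets $I$ of $[N]$, and operations are performed for each $I$ separately. Let $1_x$ be the multiplication by the indicator function of the unit ball centered at $x$. Put
\[ \rho_i(x,y)=\max(|x-y|,\ell_i(x),\ell_i(y)). \]

\begin{defn}
A family $k=(k_I)$ of operators on $L^2(\R^d)$ is \emph{$\delta$-local} if, for some constant $c$ and for all $x$, $y$ and $i\in I$,
\begin{equation}\label{eq:local}
\|1_xk_I1_y\|\leq c\,e^{-\delta\sqrt{|x-y|}},\qquad \|1_x(k_I-k_{I\setminus i})1_y\|\leq c\,e^{-\delta\sqrt{\rho_i(x,y)}} .
\end{equation}
Let $\fB_\delta$ be the space of $\delta$-local families such that $k_I=1_{C_I}k_I1_{C_I}$ and $k_I$ commutes with the translations by $V_I$.

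Let $\fV_\delta$ be the space of families $(u_I)$ of functions such that $u_I$ vanishes outside $C_I$, is invariant under $V_I$, and satisfies
\begin{equation}\label{eq:localvec}
\|1_xu_I\|_{L^2}\leq c,\qquad \|1_x(u_I-u_{I\setminus i})\|_{L^2}\leq c\,e^{-\frac\delta2\sqrt{\max(\ell_i(x),0)}} .
\end{equation}
Let $\fV^0_\delta$ be the subspace on which $u_I=0$ for all $I\neq[N]$. These are Banach spaces, with the best constant $c$ as norm.
\end{defn}

The second bound in \eqref{eq:local} says that the wall $i$ is not felt far away from it. For $u\in\fV_\delta^0$, the function $u_{[N]}$ decays like $e^{-c\sqrt{|x|}}$. The integral of the product of the $[N]$-components is therefore a continuous pairing on $\fV_\delta\times\fV^0_\delta$.

Let $\fF$ be the class of restrictions to $[0,\infty)$ of compactly supported functions of Gevrey order $3/2$. For $\varphi\in\fF$, we write $\varphi(\Delta)$ for the family $(\varphi(\Delta_I))$, extended by zero outside $C_I$. For $L>0$, let $(U_Lu)(x)=L^{d/2}u(Lx)$.

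\begin{lemma}\label{lem:algebra}
The following hold.
\begin{enumerate}
\item Products of $\delta$-local families are $\delta$-local, and $\delta$-local families preserve the bounds \eqref{eq:localvec}. In particular $\fB_\delta$ is a Banach algebra, up to equivalence of norms, and it acts continuously on $\fV_\delta$ and $\fV_\delta^0$.
\item If $\varphi\in\fF$, then $\varphi(\Delta)\in\fB_\delta$ for every $\delta$.
\item For $\varrho>1$, the map $k\mapsto U_\varrho kU_\varrho^{-1}$ is bounded from $\fB_\delta$ to $\fB_{\delta\sqrt\varrho}$, and $U_\varrho$ is bounded from $\fV_\delta$ to $\fV_{\delta\sqrt\varrho}$.
\item If $\delta'>\delta$ and $\varphi\in\fF$, then $k\mapsto\varphi(\Delta)k\varphi(\Delta)$ is compact from $\fB_{\delta'}$ to $\fB_\delta$, and $\varphi(\Delta)$ is compact from $\fV_{\delta'}$ to $\fV_\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The identity is a constant multiple of $\int1_z\,dz$. Insert it between the two factors, and write
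\[ k_Ik'_I-k_{I\setminus i}k'_{I\setminus i}=(k_I-k_{I\setminus i})k'_I+k_{I\setminus i}(k'_I-k'_{I\setminus i}). \]
The bounds follow from $\rho_i(x,y)\leq|x-z|+\rho_i(z,y)$, from the symmetry of $\rho_i$, and from
\[ \sqrt A+\sqrt B\geq\sqrt{A+B}+(2-\sqrt2)\sqrt{\min(A,B)} . \]
The last term makes the integral over $z$ converge. The proof for vectors is the same. There, the remaining half of $\delta$ makes the integral converge.

(2) We have $\varphi(\Delta_I)=\int\widehat\varphi(s)\cos(s\sqrt{\Delta_I})\,ds$, where $\widehat\varphi$ is the Fourier transform of $\lambda\mapsto\varphi(\lambda^2)$. The Gevrey condition gives $\widehat\varphi(s)=O(e^{-c|s|^{2/3}})$. Waves propagate at speed one. Hence $1_x\cos(s\sqrt{\Delta_I})1_y$ vanishes for $|s|<|x-y|-2$, and it does not change when $I$ is replaced by $I\setminus i$ if $|s|<\rho_i(x,y)-2$.

(3) The dilation multiplies $|x-y|$, $\ell_i$ and $\rho_i$ by $\varrho$. A ball of radius $\varrho$ is covered by boundedly many unit balls.

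(4) Take a bounded sequence in $\fB_{\delta'}$, and consider its images. By Rellich's theorem, the product of $\varphi(\Delta_I)$ with the indicator function of a ball is a compact operator. So, along a subsequence, the blocks $1_x(\cdot)1_y$ of the images converge in norm, locally uniformly in $(x,y)$.

The convergence is in fact uniform in $(x,y)$, as we see by induction on $|I|$. Blocks with $|x-y|$ large are uniformly small. Blocks with $\ell_i(x)$ large for some $i\in I$ are uniformly close to the blocks for $I\setminus i$. The remaining non-zero blocks have $(x,y)$ in a bounded set, up to a translation by $V_I$.

Uniform convergence and boundedness in $\fB_{\delta'}$ imply convergence in $\fB_\delta$. The argument for vectors is identical.
\end{proof}

\subsection{A functional equation between two scales}

Fix non-negative functions $\psi,\chi\in\fF$ such that
\[ \psi=1\text{ on }[0,\tfrac12],\quad\psi=0\text{ on }[1,\infty),\qquad\chi=1\text{ on }[0,1],\quad\chi=0\text{ on }[2,\infty). \]
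Let $J$ be the multilinear interpolation
\[ (Jf)(x)=\sum_nf(n)\prod_j\max(1-|x_j-n_j|,0). \]
After translating $D$ by a lattice vector far inside $C$, we may assume that $J$ maps $\ell^2(D_I)$ into $H^1_0(C_I)$ for every $I$. Put $J_L=U_LJ$ and $B_L=\chi(\Delta)J_L$.

For each $I$, consider the following operator, compressed to $\ell^2(D_I)$:
\[ K_L(z)=L^2(1-P)+z+B_L^*\psi(\Delta)B_L . \]
It is the rescaled generator of the walk, with an extra killing term which acts only on wavelengths of order at least $L$. We compare its inverse with the continuous analogue by setting
\[ \Gamma_L=B_LK_L^{-1}B_L^*,\qquad\Gamma_\infty=\frac{\chi(\Delta)^2}{\Delta+z+\psi(\Delta)},\qquad Y_L=\Gamma_L-\Gamma_\infty . \]

We extend $v$ and $w$ to families as follows. Put $v_I=0$ for $I\neq[N]$, and do the same for $w$ if it has finite support. Otherwise, Farkas' lemma shows that $|w|$ is a constant multiple of $\exp(-\sum_{i\in I_0}u_i\ell_i)$, for some $I_0\subset[N]$ and some $u_i>0$. We then put $w_I=w\,1_{D_I}$ if $I\supset I_0$, and $w_I=0$ if not. With $v$ evaluated at $\eps=z/L^2$, define
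\[ f_L=LB_LK_L^{-1}v,\qquad g_L=LB_L(K_L^{\mathsf T})^{-1}w,\qquad A_L=L^2\langle w,K_L^{-1}v\rangle . \]

Given $\delta$ and $z_0$, let $\bB$, $\bV$ and $\bV^0$ be the Banach spaces of bounded holomorphic maps from the disc $|z|<z_0$ to $\fB_\delta$, $\fV_\delta$ and $\fV_\delta^0$. The next statement is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:initial}
One can choose $\delta>0$ and $z_0\in(0,\frac18)$ so that, for all large $L$:
\begin{enumerate}
\item $K_L(z)$ is invertible for $|z|<2z_0$, and $Y_L\in\bB$, $f_L\in\bV^0$, $g_L\in\bV$; moreover $g_L\in\bV^0$ if $w$ has finite support;
\item $Y_L$ tends to $0$ in $\bB$ as $L\to\infty$;
\item the component $Y_{L,\emptyset}$ is $O(L^{-\eta})$ for some $\eta>0$, in the norm given by the first bound of \eqref{eq:local}.
\end{enumerate}
\end{prop}

Fix $\varrho\in\{2,3\}$. Put $U=U_\varrho$, $\chi_\varrho=\chi(\varrho^2\Delta)$ and $\tau=\psi(\Delta)-\varrho^{-2}\psi(\varrho^2\Delta)$.

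\begin{prop}\label{prop:funceq}
For large $L$, the following equations hold, where the right-hand sides are evaluated at $z/\varrho^2$:
\begin{align}
\Gamma_{\varrho L}(z)&=\varrho^{-2}\,U\chi_\varrho(1-\Gamma_L\tau)^{-1}\Gamma_L\chi_\varrho U^{-1},\label{eq:RGG}\\
f_{\varrho L}(z)&=\varrho^{-1}\,U\chi_\varrho(1-\Gamma_L\tau)^{-1}f_L,\qquad
g_{\varrho L}(z)=\varrho^{-1}\,U\chi_\varrho(1-\Gamma_L^{\mathsf T}\tau)^{-1}g_L,\label{eq:RGf}\\
A_{\varrho L}(z)&=A_L+\langle g_L,\tau(1-\Gamma_L\tau)^{-1}f_L\rangle .\label{eq:RGA}
\end{align}
Moreover, let $Z$ be a compact subset of $\{|z|<z_0\}\setminus(-\infty,0]$. For large $L$ and $z\in Z$, the operator $1-P+z/L^2$ is invertible, and
\begin{equation}\label{eq:G}
G(z/L^2)=A_L(z)+\big\langle g_L(z),\psi(\Delta)\big(1-\Gamma_L(z)\psi(\Delta)\big)^{-1}f_L(z)\big\rangle .
\end{equation}
\end{prop}

\begin{proof}
Since $\Delta U=\varrho^2U\Delta$ and $\chi_\varrho\chi(\Delta)=\chi_\varrho$, we have $B_{\varrho L}=U\chi_\varrho B_L$. It follows that
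\[ K_{\varrho L}(z)=\varrho^2\big(K_L(z/\varrho^2)-B_L^*\tau B_L\big). \]
We also have $L^2(1-P)+z=K_L(z)-B_L^*\psi(\Delta)B_L$. All the formulas then follow from the identity
\[ (K-B^*XB)^{-1}=K^{-1}+K^{-1}B^*X(1-BK^{-1}B^*X)^{-1}BK^{-1}, \]
applied with $X=\tau$ and with $X=\psi(\Delta)$.

It remains to check that the inverses exist in the algebra $\fB_\delta$ with a unit adjoined. For $\Gamma_\infty$ in place of $\Gamma_L$, they are
\[ 1+\frac{\tau}{\Delta+\varrho^{-2}\big(z+\psi(\varrho^2\Delta)\big)}\qquad\text{and}\qquad1+\frac{\psi(\Delta)}{\Delta+z}, \]
and Lemma~\ref{lem:algebra}(2) applies. Since $Y_L\to0$, a Neumann series gives the inverses for large $L$. They are analytic functions of $Y_L$. All pairings converge absolutely, because one of the two factors lies in $\fV_\delta^0$.
\end{proof}

\section{Singular expansions and spectrum of the cone}\label{sec:main}

A direct computation shows that $\Gamma_\infty$ is a fixed point of \eqref{eq:RGG}. Therefore
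\begin{equation}\label{eq:RGY}
Y_{\varrho L}=TY_L+\mathcal Q(Y_L),
\end{equation}
where $\mathcal Q$ is analytic near $0$ in $\bB$ and vanishes to second order. The linear part of \eqref{eq:RGY}, and the value of \eqref{eq:RGf} at $Y_L=0$, are given by
\[ (Tk)(z)=\varrho^{-2}\,U\sigma\,k(z/\varrho^2)\,\sigma U^{-1},\qquad(T'u)(z)=\varrho^{-1}\,U\sigma\,u(z/\varrho^2). \]
Here $\sigma=\sigma(\Delta,z)$, with
\[ \sigma(\lambda,z)=\chi(\varrho^2\lambda)\,\frac{\varrho^2\lambda+z+\varrho^2\psi(\lambda)}{\varrho^2\lambda+z+\psi(\varrho^2\lambda)} . \]
Note that $\sigma(0,0)=\varrho^2$. We first determine the spectra of $T$ and $T'$.

\begin{lemma}\label{lem:spectrum}
The operator $T$ is compact on $\bB$, and $T'$ is compact on $\bV$ and on $\bV^0$. Consider an eigenvector with non-zero eigenvalue $\lambda$, and let $I$ be minimal among the indices of its non-zero components. Then there are $\alpha,\alpha'\in\cA_I$ and $n\in\N$ such that
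\[ \lambda=\varrho^{-(\alpha+\alpha'+c_I-2+n)}\quad\text{for }T,\qquad\lambda=\varrho^{-(\alpha+c_I-d/2-1+2n)}\quad\text{for }T'. \]
\end{lemma}

\begin{proof}
If $k$ is bounded in $\bB$, then $Tk$ is holomorphic and bounded on $|z|<2z_0$, with values in $\fB_{\delta\sqrt\varrho}$. It is unchanged by multiplication on both sides by $\varphi(\Delta)$, where $\varphi\in\fF$ equals $1$ on $[0,2]$. By Lemma~\ref{lem:algebra}(4), its values lie in a fixed compact subset of $\fB_\delta$. Montel's theorem then shows that $T$ is compact. The same argument applies to $T'$.

Let $Tk=\lambda k$, and write $x=x'+x''\in V_I^\perp\oplus V_I$. On $C_I$, the quantity $\max_{i\in I}\ell_i(x)$ is comparable with $|x'|$. Since $k_{I\setminus i}=0$ for all $i\in I$, the blocks $1_xk_I1_y$ decay faster than any power of $|x-y|+|x'|+|y'|$.

Let $h_j$ be the homogeneous harmonic functions on $C_I\cap V_I^\perp$ which extend a real orthonormal basis of spherical Dirichlet eigenfunctions, and let $\alpha_j\in\cA_I$ be their degrees. Put $\nu_j=\alpha_j+c_I/2-1$. With $\mathrm J_\nu$ the Bessel function, set
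\[ E_{j,\kappa}(x')=h_j(x')\,(\kappa|x'|)^{-\nu_j}\mathrm J_{\nu_j}(\kappa|x'|). \]
This is an entire function of $\kappa^2$, and its derivatives in $\kappa^2$ grow at most polynomially in $x'$ for $\kappa\geq0$. The functions $e^{i\zeta\cdot x''}E_{j,\kappa}(x')$ diagonalize $\Delta_I$, with eigenvalue $\kappa^2+|\zeta|^2$. When $I=\emptyset$, we simply take $E=1$ and omit $\kappa$.

Define the symbol
\[ \widehat k_{jj'}(\kappa,\kappa',\zeta,z)=\int E_{j',\kappa'}(x')\;e^{-i\zeta\cdot x''}\,k_I(z)\big(e^{i\zeta\cdot x''}E_{j,\kappa}\big)\,dx' . \]
The integrand does not depend on $x''$, because $k_I$ commutes with translations. By the decay of the blocks, $\widehat k_{jj'}$ is a smooth function of $(\kappa^2,\kappa'^2,\zeta,z)$. By Fourier--Bessel inversion, one of these symbols is not identically zero.

Since $E_{j,\kappa}(x'/\varrho)=\varrho^{-\alpha_j}E_{j,\kappa/\varrho}(x')$, the equation $Tk=\lambda k$ gives
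\begin{multline*}
\lambda\,\widehat k_{jj'}(\kappa,\kappa',\zeta,z)=\varrho^{-2-c_I-\alpha_j-\alpha_{j'}}\,\sigma\Big(\frac{\kappa^2+|\zeta|^2}{\varrho^2},z\Big)\,\sigma\Big(\frac{\kappa'^2+|\zeta|^2}{\varrho^2},z\Big)\\
\times\widehat k_{jj'}\Big(\frac\kappa\varrho,\frac{\kappa'}\varrho,\frac\zeta\varrho,\frac z{\varrho^2}\Big).
\end{multline*}
If the Taylor series of $\widehat k_{jj'}$ at the origin were zero, iterating this equation would give $\widehat k_{jj'}=0$. So it has a part of lowest degree $n$, where $\zeta$ has degree $1$ and $\kappa^2,\kappa'^2,z$ have degree $2$. Comparing these parts, and using $\sigma(0,0)=\varrho^2$, we obtain the value of $\lambda$.

For an eigenvector $u$ of $T'$, we use $\widehat u_j(\kappa,z)=\int E_{j,\kappa}\,u_I(z)\,dx'$. It satisfies
\[ \lambda\,\widehat u_j(\kappa,z)=\varrho^{d/2-1-c_I-\alpha_j}\,\sigma(\kappa^2/\varrho^2,z)\,\widehat u_j(\kappa/\varrho,z/\varrho^2), \]
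and we conclude in the same way.
\end{proof}

Let $\Theta\subset\R$ be locally finite and bounded below. We say that a sequence $(x_m)$ in a Banach space has an \emph{expansion of order $R$ with exponents in $\Theta$} if there are vector-valued polynomials $P_\beta$ such that
\[ x_m=\sum_{\beta\in\Theta,\ \beta<R}\varrho^{-\beta m}P_\beta(m)+O(\varrho^{-R'm})\quad\text{for every }R'<R . \]
These polynomials are unique. The expansion is \emph{complete} if it exists for every $R$.

\begin{lemma}\label{lem:linear}
Let $T_0$ be a compact operator whose non-zero eigenvalues lie in $\varrho^{-\Theta}$, and suppose that $x_{m+1}=T_0x_m+y_m$. If $(y_m)$ has an expansion of order $R$ with exponents in $\Theta$, then so does $(x_m)$.
\end{lemma}

\begin{proof}
For $\lambda\neq0$ and a polynomial $P$, the equation $\lambda Q(m+1)-T_0Q(m)=P(m)$ has a polynomial solution $Q$. Indeed, its left-hand side is $(\lambda\partial+\lambda-T_0)Q$, where $\partial$ is the difference operator. On the generalized eigenspace of $\lambda$, the operator $\lambda-T_0$ is nilpotent and $\partial$ is onto. On the invariant complement, $\lambda-T_0$ is invertible and $\partial$ is locally nilpotent.

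After subtracting such solutions, we may assume that $y_m=O(\varrho^{-R'm})$. Here $R'<R$ is larger than all the elements of $\Theta$ below $R$. Split the space according to whether the spectrum of $T_0$ lies inside or outside the circle of radius $\varrho^{-R'}$. The inner component of $x_m$ is $O(\varrho^{-R'm})$. The outer component lives in a space of finite dimension, and it equals
\[ T_0^m\Big(x_0+\sum_{j\geq0}T_0^{-j-1}y_j\Big)+O(\varrho^{-R'm}). \]
The Jordan decomposition of $T_0$ on that space gives the result.
\end{proof}

We can now describe the singularity of $G$.

\begin{prop}\label{prop:singular}
Put $\Xi=\Xe$ if $w$ has finite support, and $\Xi=\Xt$ otherwise. The function $G$ is holomorphic for small $\eps\neq0$ with $|\arg\eps|<3\pi/4$. There are constants $a_n$ and polynomials $Q_\gamma$ such that, for every $R$ and uniformly in this sector,
\[ G(\eps)=\sum_{0\leq n<R}a_n\eps^n+\sum_{\gamma\in\Xi,\ \gamma-1\leq R}\eps^{\gamma-1}Q_\gamma(\log\eps)+O(|\eps|^R). \]
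\end{prop}

\begin{proof}
We take $L=\varrho^m$ with $m$ large, and we index all objects by $m$.

\textbf{Step 1: $Y_m$ decays exponentially.} Let $\Pi$ be the spectral projection of $T$ for the eigenvalues of modulus at least $1$. It has finite rank. The map $k\mapsto k_\emptyset$ is injective on its range. Otherwise, its kernel would contain an eigenvector with $|\lambda|\geq1$ and $k_\emptyset=0$, which Lemma~\ref{lem:spectrum} excludes.

This map intertwines $T$ with the compact operator defined by the same formula for $N=0$. So it also intertwines the spectral projections of the two operators. Hence $\|\Pi k\|\leq c\|k_\emptyset\|$, and Proposition~\ref{prop:initial}(3) gives $\Pi Y_m=O(\varrho^{-\eta m})$.

On $\ker\Pi$, choose an equivalent norm for which $T$ has norm $\theta<1$. Since $Y_m\to0$, equation \eqref{eq:RGY} yields
\[ \|(1-\Pi)Y_{m+1}\|\leq(\theta+o(1))\,\|(1-\Pi)Y_m\|+O(\varrho^{-\eta m}). \]
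After decreasing $\eta$, we obtain $Y_m=O(\varrho^{-\eta m})$ with $0<\eta<1$.

\textbf{Step 2: expansion of $Y_m$.} Suppose that $Y_m$ has an expansion of order $R\geq\eta$ with exponents in $\cM\setminus\{0\}$. This is true for $R=\eta$. As $\mathcal Q$ is analytic and vanishes to second order, $\mathcal Q(Y_m)$ has such an expansion of order $R+\eta$.

By Lemmas~\ref{lem:spectrum} and~\ref{lem:linear}, the sequence $Y_m$ then has an expansion of order $R+\eta$, with exponents in $\cM\cup\{-1,-2\}$. The non-positive exponents do not occur, since $Y_m\to0$. By induction, $Y_m$ has a complete expansion with exponents in $\cM\setminus\{0\}$.

\textbf{Step 3: expansions of $f_m$, $g_m$ and $A_m$.} Equation \eqref{eq:RGf} reads $f_{m+1}=T'f_m+\mathcal E(Y_m)f_m$, where $\mathcal E$ is analytic, operator-valued and zero at $0$. In particular $f_m$ grows at most exponentially, so it has an (empty) expansion of some negative order. Each application of Lemma~\ref{lem:linear} raises this order by $\eta$.

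Thus $f_m$ has a complete expansion in $\bV^0$, with exponents in $\cA+d/2-1+\cM$. In the same way, $g_m$ has a complete expansion with exponents in the union of the sets $\cA_I+c_I-d/2-1+\cM$. Only $I=[N]$ is needed when $w$ has finite support. So the pairings in \eqref{eq:RGA} and \eqref{eq:G} have complete expansions with exponents in $2\Xi-2$.

We apply Lemma~\ref{lem:linear} to \eqref{eq:RGA}, with the compact operator $A(z)\mapsto A(z/\varrho^2)$ on bounded holomorphic functions. Its eigenvalues are the numbers $\varrho^{-2n}$, with $n\in\N$. A term of the expansion of $A_m$ whose exponent is not in $2\Xi-2$ solves the homogeneous equation. It is therefore of the form $a_n(z\varrho^{-2m})^n$.

By \eqref{eq:G}, the function $G$ is holomorphic in the required sector, and
\begin{equation}\label{eq:Gm}
G(z\varrho^{-2m})\sim\sum_na_n(z\varrho^{-2m})^n+\sum_{\gamma\in\Xi}\varrho^{-2m(\gamma-1)}P_\gamma(m,z).
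\end{equation}
This expansion is locally uniform for $z$ in the slit disc. The $P_\gamma$ are polynomial in $m$ and holomorphic in $z$.

\textbf{Step 4: there are no log-periodic oscillations.} With $\eps=z\varrho^{-2m}$, write the term of index $\gamma$ in \eqref{eq:Gm} as
\[ \eps^{\gamma-1}\sum_jc_{\gamma,j}(z)(\log\eps)^j . \]
The left-hand side of \eqref{eq:Gm} is unchanged when $(m,z)$ is replaced by $(m+1,\varrho^2z)$. By uniqueness, $c_{\gamma,j}(\varrho^2z)=c_{\gamma,j}(z)$. We thus obtain an expansion of $G(\eps)$, uniform in the sector, whose coefficients are holomorphic and invariant under $\eps\mapsto\varrho^2\eps$.

We have one such expansion for $\varrho=2$ and one for $\varrho=3$. Compare their coefficients one by one, in order of decreasing size of $\eps^\beta(\log\eps)^j$. At each stage we meet two continuous functions of $\log\eps$, with periods $\log4$ and $\log9$, whose difference tends to $0$ as $\eps\to0^+$. The periods are incommensurable, so the two functions equal the same constant for $\eps>0$. By holomorphy, they equal this constant in the whole sector.
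\end{proof}

We return to a general non-singular model.

\begin{thm}\label{thm:main}
Let $a,b\in D$.
\begin{enumerate}
\item There are an integer $p\geq1$ and polynomials $P_{\zeta,\gamma}$ such that, for every $R$,
\[ e_n(a,b)=\mu^n\sum_{\zeta^p=1}\zeta^n\sum_{\gamma\in\Xe,\ \gamma\leq R}n^{-\gamma}P_{\zeta,\gamma}(\log n)+O(\mu^nn^{-R}), \]
where $\Xe$ is the set attached to the centered model.
\item If $I_1\neq\emptyset$, the same statement holds for $q_n(a)$, with $\mu_1$ in place of $\mu$ and with the set $\Xt$ of the quotient model. If $I_1=\emptyset$, then $q_n(a)/\mu_1^n$ converges exponentially fast.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:tilt} and Lemma~\ref{lem:total}, it is enough to treat a series $\cG$ of the form \eqref{eq:cG}. If $I_1=\emptyset$, the quotient lattice is a point. Then $\cG(t)$ is the quotient by $1-t$ of a function holomorphic beyond the unit circle, and we are done.

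In the other cases, let $\widehat P(\theta)=\sum_sp_se^{is\cdot\theta}$. We have $|\widehat P(\theta)|=1$ exactly when all the $e^{is\cdot\theta}$ are equal to the same number $\zeta$. These numbers form a group. It is finite, because the origin is a non-trivial combination of steps with non-negative integer coefficients. So it is the group of $p$-th roots of unity, for some $p$.

The operator $P$ is a compression of a normal operator, so its spectrum lies in the convex hull of the values of $\widehat P$. Hence $1-tP$ is invertible when $|t|\leq1$ and $t^p\neq1$. Conjugation by $e^{\eta|n|}$ changes $P$ by $O(\eta)$. So $1-tP$ is also invertible on spaces with a small exponential weight, and $\cG$ is holomorphic near every such $t$.

Let $\zeta^p=1$, and choose $\theta$ as above. Conjugation by the character $e^{in\cdot\theta}$ multiplies $P$ by $\zeta^{-1}$. Thus $\cG(\zeta t)$ is again of the form \eqref{eq:cG}, for another admissible pair. Proposition~\ref{prop:singular} therefore describes $\cG$ near each point $\zeta$, in a sector of opening larger than $\pi$.

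We conclude by the transfer theorem for finitely many dominant singularities \cite[Chapter VI]{FS}. A term $\eps^{\gamma-1}Q(\log\eps)$ contributes terms $n^{-\gamma-j}$, with $j\in\N$, multiplied by polynomials in $\log n$. The sets $\Xe$ and $\Xt$ are stable under adding $1$. The terms $a_n\eps^n$ are holomorphic and contribute nothing.
\end{proof}

\begin{cor}\label{cor:poly}
Let $W$ be the operator $(Wf)(b)=\sum_s\omega_sf(b-s)$ on functions on $D$, extended by zero. As a function of $b$, every coefficient of the polynomial $P_{\zeta,\gamma}$ in Theorem~\ref{thm:main}(1) is annihilated by a power of $W-\mu\zeta$. As a function of $a$, it is annihilated by a power of $W^{\mathsf T}-\mu\zeta$.
\end{cor}

\begin{proof}
Insert the expansion into $e_{n+1}(a,\cdot)=We_n(a,\cdot)$. This expresses $(W-\mu\zeta)P_{\zeta,\gamma}$ linearly in terms of the coefficients of the $P_{\zeta,\gamma-j}$ with $j\geq1$. The set $\Xe$ is bounded below, so the claim follows by induction. The argument for $a$ is symmetric.
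\end{proof}

Our last result shows that the higher eigenvalues of the cone do occur. It extends the criterion of \cite{BRS} from the first eigenvalue to the whole spectrum.

\begin{thm}\label{thm:visible}
Let $\alpha\in\cA$, and assume that $\nu=\alpha+d/2-1$ is not an integer. Then there are $a,b\in D$ such that the expansion of $\langle\delta_b,(1-P+\eps)^{-1}\delta_a\rangle$ contains a term $\eps^\nu Q(\log\eps)$ with $Q\neq0$.

In particular, suppose that the weights are algebraic and that $\cA$ contains an irrational number. Then $\sum_ne_n(a,b)t^n$ is not $D$-finite for some $a,b\in D$.
\end{thm}

\begin{proof}
Let $h$ be a real homogeneous harmonic function of degree $\alpha$ on $C$ which vanishes on the boundary. Put $F(x)=\varphi(|x|)h(x)$, where $\varphi\geq0$ is non-zero, smooth and compactly supported in $(0,\infty)$. The Hankel transform gives
\[ \langle F,(\Delta+\eps)^{-1}F\rangle=\int_0^\infty\frac{\kappa^{2\nu+1}\Phi(\kappa^2)^2}{\kappa^2+\eps}\,d\kappa , \]
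where $\Phi$ is entire and $\Phi(0)\neq0$. Near $\eps=0$, this is the sum of a holomorphic function and of
\[ -\frac{\pi}{2\sin\pi\nu}\,\eps^\nu\,\Phi(-\eps)^2 . \]

Let $L_0$ be a large power of $\varrho$. Take for $v$ and $w$ the restriction to $D$ of $L_0^{-1}J_{L_0}^*F$, which has finite support. Fix $z\in(0,z_0)$, and put
\[ x_m=G\big(z/(L_0\varrho^m)^2\big). \]
By Steps 2 and 3 of Appendix~\ref{app}, the data $f_{L_0}$, $g_{L_0}$ and $A_{L_0}$ are bounded independently of $L_0$. The estimate $Y_{L_0\varrho^m}=O(\varrho^{-\eta m})$ is also uniform in $L_0$.

The constructions in Lemma~\ref{lem:linear}, and in Steps 2 and 3 of the proof of Proposition~\ref{prop:singular}, depend only on such bounds. So, for a fixed $R>2\nu$, the sequence $(x_m)$ has an expansion of order $R$ whose degrees, coefficients and remainder are bounded uniformly in $L_0$.

On the other hand, Step 5 of Appendix~\ref{app} shows that, for each $m$,
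\[ x_m\longrightarrow\langle F,(\Delta+z\varrho^{-2m})^{-1}F\rangle\qquad\text{as }L_0\to\infty . \]
Along a subsequence, the coefficients of the expansions converge. By uniqueness, their limits are the coefficients of the limit sequence. So the term with exponent $2\nu$ is non-zero for some $L_0$. The first claim follows by bilinearity.

If the weights are algebraic and an excursion series is $D$-finite, then it is a $G$-function. By the theorem of Andr\'e, Chudnovsky and Katz, its local exponents at every point are then rational (see \cite[Theorem 3]{BRS}). Since $\eps$ is a local coordinate at $t=1/\mu$, the second claim follows from \eqref{eq:tilt}.
\end{proof}

\appendix
\section{Locality of the lattice resolvents}\label{app}

In this appendix we prove Proposition~\ref{prop:initial}. We place the lattice point $n$ at $n/L$, so that the blocks $1_x$ and the notion of $\delta$-locality make sense on $\ell^2(\Z^d)$. Inverses on $\ell^2(D_I)$ are extended by zero. The operator $J_L$ has range $O(1/L)$, so $B_L$ is $\delta$-local for every $\delta$, uniformly in $L$.

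Let $\nabla_j$ be the difference operator in the direction $j$, and put
\[ \|f\|_1^2=\|f\|^2+\sum_j\|L\nabla_jf\|^2 . \]
The constants in Steps 1 to 5 do not depend on $L$.

\medskip
\textbf{Step 1: coercivity.} Since $\cS$ generates $\Z^d$, we have $1-\operatorname{Re}\widehat P(\theta)\geq c|\theta|^2$ on $[-\pi,\pi]^d$. So the real part of the Hermitian form of $L^2(1-P)$ dominates $\sum_j\|L\nabla_jf\|^2$, and this in turn dominates $\|\nabla J_Lf\|^2$.

The norms $\|J_Lf\|$ and $\|f\|$ are comparable, and $\lambda+\psi(\lambda)\geq\frac12$ for $\lambda\geq0$. As $J_Lf\in H_0^1(C_I)$, it follows that
\begin{equation}\label{eq:coercive}
\operatorname{Re}\langle\overline f,K_L(z)f\rangle\geq c\|f\|_1^2\qquad(f\in\ell^2(D_I),\ |z|<2z_0),
\end{equation}
provided that $z_0$ is small. In particular, $K_L(z)$ is invertible.

\medskip
\textbf{Step 2: decay.} The model is centered, so the Laurent polynomial $1-\sum p_sx^s$ lies in the square of the ideal generated by the $x_j-1$. Thus, on $\Z^d$,
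\begin{equation}\label{eq:div}
L^2(1-P)=\sum_{j,l}(L\nabla_j)^*\,a_{jl}\,(L\nabla_l),
\end{equation}
where the $a_{jl}$ are fixed convolution operators of finite range.

Fix $y$, and let $\phi$ be a bounded truncation of $x\mapsto\delta_0\sqrt{1+|x-y|}$. Conjugation by $e^\phi$ changes $L\nabla_j$, its adjoint and $a_{jl}$ by operators of norm $O(\delta_0)$. By Lemma~\ref{lem:algebra}(2) and Schur's test, the same is true for $B_L^*\psi(\Delta)B_L$. So \eqref{eq:coercive} remains valid for $e^\phi K_Le^{-\phi}$, with a smaller constant, if $\delta_0$ is small.

Therefore $e^\phi K_L^{-1}e^{-\phi}$ is bounded from $\ell^2$ to the space with norm $\|\cdot\|_1$. It follows that $K_L^{-1}$ and $L\nabla_jK_L^{-1}$ satisfy the first bound of \eqref{eq:local}, with exponent $\delta_0$.

\medskip
\textbf{Step 3: removing a wall.} Let $I'=I\setminus i$, and write $K_I$ and $K_{I'}$ for the two components of $K_L$. Let $\vartheta$ be a fixed smooth function of $\ell_i$ which equals $0$ for $\ell_i\leq1$ and $1$ for $\ell_i\geq2$. For large $L$, it maps $\ell^2(D_{I'})$ to $\ell^2(D_I)$, and
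\[ K_I^{-1}-K_{I'}^{-1}=K_I^{-1}(1-\vartheta)-(1-\vartheta)K_{I'}^{-1}+K_I^{-1}(\vartheta K_{I'}-K_I\vartheta)K_{I'}^{-1}. \]
The first two terms satisfy the second bound of \eqref{eq:local} by Step 2, because $1-\vartheta$ is supported in $\{\ell_i\leq2\}$.

Put $M=B_L^*\psi(\Delta)B_L$. The middle factor of the last term is a compression of
\[ [\vartheta,L^2(1-P)]+(M_{I'}-M_I)+(\vartheta-1)M_{I'}-M_I(\vartheta-1). \]
The three terms containing $M$ satisfy the second bound of \eqref{eq:local}. By \eqref{eq:div} and the smoothness of $\vartheta$, the commutator has the form $b_0+\sum_jb_jL\nabla_j$. Here the $b_j$ are bounded, have range $O(1/L)$, and are supported in $\{0\leq\ell_i\leq3\}$.

Step 2 and the product estimate of Lemma~\ref{lem:algebra}(1) now show that $K_L^{-1}$ is $\delta_0$-local. The same then holds for $\Gamma_L$.

\medskip
\textbf{Step 4: invariance.} The operator $\Gamma_{L,I}$ commutes with the translations by $L^{-1}(\Z^d\cap V_I)$. This is a lattice of full rank in $V_I$, since the walls are rational. So $\Gamma_{L,I}$ commutes with every bounded function of the frequency $\zeta$ along $V_I$ that is periodic under the dual lattice.

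Because of the factors $\chi(\Delta_I)$, only frequencies with $|\zeta|^2\leq2$ are involved. For large $L$, any bounded function on this ball extends to a periodic one. Hence $\Gamma_{L,I}$ commutes with all the translations by $V_I$.

Thus $Y_L(z)$ is bounded in $\fB_{\delta_0}$ for $|z|<2z_0$. We take $\delta=\delta_0/2$. As in the proof of Lemma~\ref{lem:spectrum}, the family $(Y_L)$ is relatively compact in $\bB$.

\medskip
\textbf{Step 5: convergence.} Let $F\in L^2(C_I)$, and put $f=K_L^{-1}J_L^*F$. By \eqref{eq:coercive}, the functions $J_Lf$ are bounded in $H_0^1(C_I)$.

For $\varphi\in C_c^\infty(C_I)$, put $\varphi_L(n)=L^{-d/2}\varphi(n/L)$. Then $J_L\varphi_L\to\varphi$ in $L^2$. Moreover, by Taylor's formula, the vectors
\[ J_L^*\varphi-\varphi_L\qquad\text{and}\qquad L^2(1-P^{\mathsf T})\varphi_L-J_L^*\Delta\varphi \]
tend to $0$ in $\ell^2$. Pair the equation $K_Lf=J_L^*F$ with $\varphi_L$. This shows that every weak limit $u\in H^1_0(C_I)$ of $J_Lf$ satisfies
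\[ (\Delta_I+z+\psi(\Delta_I))\,u=F . \]
The solution of this equation is unique, so $Y_L(z)\to0$ weakly. Together with Step 4, this proves (2). For $z>0$, the same argument applies with $\psi$ replaced by $0$. This is the form used in Theorem~\ref{thm:visible}.

For $I=\emptyset$ and large $L$, the operator $\Gamma_{L,\emptyset}$ is the Fourier multiplier
\[ \frac{\chi(|\zeta|^2)^2\,j(\zeta/L)}{L^2\big(1-\widehat P(\zeta/L)\big)+z+\psi(|\zeta|^2)\,j(\zeta/L)} , \]
where $j$ is the squared modulus of the Fourier transform of the interpolation kernel. We have $j(0)=1$ and $L^2(1-\widehat P(\zeta/L))=|\zeta|^2+O(1/L)$ for bounded $\zeta$. So $Y_{L,\emptyset}$ has operator norm $O(1/L)$. Taking the geometric mean of this bound and of the bound with exponent $\delta_0$, we obtain (3), with $\eta=\frac12$.

\medskip
\textbf{Step 6: the vectors.} Now fix a large $L$. The families $v$ and $w$ satisfy \eqref{eq:localvec}. This is clear for $v$, and for $w$ when it has finite support. For the other choice of $w$, let $i\in I$ and $I\supset I_0$. If $i\in I_0$, then $w_I$ decays exponentially in $\ell_i$. If $i\notin I_0$, then $w_I-w_{I\setminus i}$ is supported near or behind the wall $i$.

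By Lemma~\ref{lem:algebra}(1), the families $f_L$ and $g_L$ also satisfy \eqref{eq:localvec}. It remains to check that $g_{L,I}$ is invariant under $V_I$.

Under translation by $\Z^d\cap V_I$, the function $w_I$ is multiplied by a character of modulus one. The function $g_{L,I}$ is multiplied by the same character under the rescaled translations. Its frequencies along $V_I$ therefore lie in $L$ times a fixed coset of the dual lattice of $\Z^d\cap V_I$. They also lie in the ball $|\zeta|^2\leq2$. For large $L$, the only possible frequency is $0$. So $g_{L,I}$ is invariant, and it vanishes if the character is not trivial. This proves (1). \qed

\begin{thebibliography}{BBMM21}

\bibitem[BFS98]{BFS} V.~Bach, J.~Fr\"ohlich, I.~M.~Sigal, \emph{Renormalization group analysis of spectral problems in quantum field theory}, Adv. Math. 137 (1998).

\bibitem[BF02]{BF} C.~Banderier, P.~Flajolet, \emph{Basic analytic combinatorics of directed lattice paths}, Theoret. Comput. Sci. 281 (2002).

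\bibitem[BPRT20]{BPRT} B.~Bogosel, V.~Perrollaz, K.~Raschel, A.~Trotignon, \emph{3D positive lattice walks and spherical triangles}, J. Combin. Theory Ser. A 172 (2020).

\bibitem[BBMM21]{BBMM} A.~Bostan, M.~Bousquet-M\'elou, S.~Melczer, \emph{Counting walks with large steps in an orthant}, J. Eur. Math. Soc. 23 (2021).

\bibitem[BRS14]{BRS} A.~Bostan, K.~Raschel, B.~Salvy, \emph{Non-D-finite excursions in the quarter plane}, J. Combin. Theory Ser. A 121 (2014).

\bibitem[BMM10]{BMM} M.~Bousquet-M\'elou, M.~Mishna, \emph{Walks with small steps in the quarter plane}, Contemp. Math. 520 (2010).

\bibitem[CFR20]{CFR} F.~Chapon, \'E.~Fusy, K.~Raschel, \emph{Polyharmonic functions and random processes in cones}, Proceedings of AofA 2020.

\bibitem[CGT82]{CGT} J.~Cheeger, M.~Gromov, M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

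\bibitem[CT73]{CT} J.-M.~Combes, L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem[Dau88]{Dau} M.~Dauge, \emph{Elliptic boundary value problems on corner domains}, Lecture Notes in Math. 1341, Springer, 1988.

\bibitem[DW15]{DW} D.~Denisov, V.~Wachtel, \emph{Random walks in cones}, Ann. Probab. 43 (2015).

\bibitem[DEPR24]{DEPR} T.~Dreyfus, A.~Elvey Price, K.~Raschel, \emph{Enumeration of weighted quadrant walks: criteria for algebraicity and D-finiteness}, arXiv:2409.12806.

\bibitem[DHRS18]{DHRS} T.~Dreyfus, C.~Hardouin, J.~Roques, M.~F.~Singer, \emph{On the nature of the generating series of walks in the quarter plane}, Invent. Math. 213 (2018).

\bibitem[EPNR23]{EPNR} A.~Elvey Price, A.~Nessmann, K.~Raschel, \emph{Logarithmic terms in discrete heat kernel expansions in the quadrant}, preprint, 2023.

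\bibitem[FS09]{FS} P.~Flajolet, R.~Sedgewick, \emph{Analytic combinatorics}, Cambridge University Press, 2009.

\bibitem[GR16]{GR} R.~Garbit, K.~Raschel, \emph{On the exit time from a cone for random walks with drift}, Rev. Mat. Iberoam. 32 (2016).

\bibitem[GK80]{GK} K.~Gaw\c edzki, A.~Kupiainen, \emph{A rigorous block spin approach to massless lattice theories}, Comm. Math. Phys. 77 (1980).

\bibitem[Har25]{Har} C.~Hardouin, \emph{On the $D$-finiteness of generating functions counting small steps walks in the quadrant}, arXiv:2509.22464.

\bibitem[MW19]{MW} S.~Melczer, M.~C.~Wilson, \emph{Higher dimensional lattice walks: connecting combinatorial and analytic behavior}, SIAM J. Discrete Math. 33 (2019).

\bibitem[Nes23]{Nes} A.~Nessmann, \emph{Full asymptotic expansion for orbit-summable quadrant walks and discrete polyharmonic functions}, preprint, 2023.

\bibitem[Weg72]{Weg} F.~J.~Wegner, \emph{Corrections to scaling laws}, Phys. Rev. B 5 (1972).

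\end{thebibliography}

\end{document}
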